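\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\newenvironment{proofof}[1]{\par\medskip\noindent\textbf{Proof of #1:}\ }{\hfill$\Box$\par\medskip}

\begin{document}

\title{Dimension-free rounding for lattices, affine semigroups, and additive bases}
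\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Lambda\subset\R^n$ be a lattice none of whose quotient lattices has determinant larger than one. We prove that every point of the span of $\Lambda$ can be rounded to $\Lambda$ with an error less than $e\pi$ in each coordinate. This gives a bound, with no factor depending on the dimension, on how far the holes of an affine semigroup and the exponents coming from its neighborhood complex reach into its cone. We also prove the additive basis conjecture of Jaeger, Linial, Payan, and Tarsi: in any finite abelian group of exponent $q$, every element is a subset sum of the union, with repetitions, of any $2\cdot10^6q^2$ generating sets. Both theorems follow from one criterion for a convex body to contain a lattice point.
\end{abstract}

\section{Introduction}

Fix a $d\times n$ integer matrix $A$ with columns $a_1,\ldots,a_n$, and let
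\[G=\{A\xi:\ \xi\in\Z^n_{\ge0}\}\]
be the semigroup that they generate. For $b$ to lie in $G$, the system $Ax=b$ must have an integer solution, and it must have a nonnegative real solution. These two conditions are sufficient once the real solution is far enough from the boundary of the orthant. We would like to know how far is far enough. For $d=1$ this is the Frobenius problem.

The question is really about the lattice $\Lambda=\{\lambda\in\Z^n:\ A\lambda=0\}$. If $\xi$ is an integer solution and $x$ is a real one, we need a $\lambda\in\Lambda$ that is close to $\xi-x$ in every coordinate. The obstructions are lattice-free bodies, and the maximal ones are recorded by Scarf's \emph{neighborhood complex} $S$. Each simplex $s\in S$ is a finite subset of $\Lambda$ such that no $\lambda\in\Lambda$ is strictly smaller, in every coordinate, than the coordinatewise maximum $\max(s)$. When the $a_i$ lie in an open half-space, H.~Scarf and K.~Woods \cite{SW}, extending work of D.~Bayer and B.~Sturmfels \cite{BS}, show that
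\begin{equation}\label{GF}
\sum_{b\in G}\z^b=\frac{\sum_{s\in S/\Lambda}(-1)^{\dim s}\,\z^{A\cdot\max(s)}}{\prod_i(1-\z^{a_i})}.
\end{equation}
So the structure of $G$ is governed by the size of these bodies.

There is one evident reason for a lattice-free body to be large: the lattice, or one of its quotients, may be sparse. Let $\Lambda\subset\R^n$ now be any lattice, of any positive rank. A \emph{lattice projection} of rank $m\ge1$ is a linear map $P:\lin\Lambda\to\R^m$ with $P\Lambda=\Z^m$. Its \emph{quotient lattice} $\Lambda_P$ is the orthogonal projection of $\Lambda$ to the orthogonal complement of $\ker P$ in $\lin\Lambda$. Define
\[\eta(\Lambda)=\max_P\ (\det\Lambda_P)^{1/m}.\]
Our first theorem says that this number controls the rounding error, with no loss in the dimension.

\begin{theorem}\label{Cube}
Given a lattice $\Lambda\subset\R^n$ and a point $x\in\lin\Lambda$, there is a $\lambda\in\Lambda$ such that
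\[\|x-\lambda\|_\infty<e\pi\,\eta(\Lambda).\]
\end{theorem}

Up to the constant, this is best possible for every lattice, once the lattice is suitably rotated. Indeed, rotate so that a maximizing $\Lambda_P$ spans a coordinate subspace. Comparing volumes in that subspace shows that some $x$ is at distance at least $\eta(\Lambda)/2$ from $\Lambda$.

Earlier bounds of this kind grow with the dimension. R.~Kannan and L.~Lov\'asz \cite{KL} estimated covering radii by the volumes of lattice projections. V.~Reis and T.~Rothvoss \cite{RR} showed that this estimate is correct to within $O(\log^3n)$, and B.~Letwin, Reis, and Rothvoss \cite{LRR} improved the factor to $O(\log^{3/2}n)$. By an example in \cite{KL}, no such theorem for general bodies can lose less than $\log n$. Bounds that require the body to have large Gaussian measure lose $\sqrt{\log n}$ for the cube.

Two consequences of Theorem \ref{Cube} were known, up to the constant. First, lattices with $\eta\le1$ have Euclidean covering radius $O(\sqrt n)$. O.~Regev and N.~Stephens-Davidowitz \cite{RS} derived this from the slicing conjecture, which B.~Klartag and J.~Lehec \cite{KLe} later proved. Second, a lattice generated by vectors of length at most one has $\eta\le1$, and here a bounded rounding error follows from the recent proof of the Koml\'os conjecture by S.~Guo, E.~Fang, and J.~Lu \cite{GFL}. A typical lattice of determinant one, however, has $\eta=1$ (see \cite{ShW}) and no nonzero vector shorter than a constant times $\sqrt n$.

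Here is what the theorem says about $G$.

\begin{corollary}\label{Semigroup}
Let $\Lambda=\{\lambda\in\Z^n:\ A\lambda=0\}$ be nonzero, and let $R=e\pi\,\eta(\Lambda)$. If $b\in A\Z^n$, and $b=Ax$ for a real vector $x$ with all $x_i\ge R-1$, then $b\in G$. No exponent $A\cdot\max(s)$ in \eqref{GF} is of the form $Ax$ with all $x_i\ge R$.
\end{corollary}

\begin{proof}
If $A\xi=Ax$ with $\xi\in\Z^n$, then Theorem \ref{Cube} gives a $\lambda\in\Lambda$ with $\xi_i-\lambda_i>x_i-R$ for all $i$. In the first case, the integer vector $\xi-\lambda$ is nonnegative. In the second, taking $\xi=\max(s)$ would give $\lambda<\max(s)$.
\end{proof}

The best threshold in the first statement is the \emph{diagonal Frobenius number} of I.~Aliev and M.~Henk \cite{AH}, who bounded it by $O(n^{3/2}\det\Lambda)$. Note that $\eta(\Lambda)\le\det\Lambda$ for a sublattice of $\Z^n$.

Now suppose that $\Lambda$ has finite index in $\Z^n$, and that we want to represent every element of $\Z^n/\Lambda$ using only the coefficients $0$ and $1$. An unspecified constant is of no use here, because we must round inside a cube of side $3$. Our method is precise enough to do this.

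\begin{theorem}\label{Additive}
Let $H$ be a finite abelian group with $qH=0$, and let each of $B_1,\ldots,B_c$ generate $H$. If $c\ge2\cdot10^6q^2$, then every element of $H$ is the sum of a submultiset of the multiset union of $B_1,\ldots,B_c$.
\end{theorem}

For $H=(\Z/q\Z)^k$ with $q$ prime, the existence of a $c$ independent of $k$ is the \emph{additive basis conjecture} of F.~Jaeger, N.~Linial, C.~Payan, and M.~Tarsi \cite{JLPT}. N.~Alon, Linial, and R.~Meshulam \cite{ALM} proved that $O(q\log k)$ bases are enough. J.~Nagy, P.~P.~Pach, and I.~Tomon \cite{NPT} proved a weak form, in which $O(\log q)$ different coefficients are allowed, and Y.~Yu \cite{Yu} settled the case $q=3$. To our knowledge, the conjecture was open for every prime $q\ge5$. Cyclic groups show that $c\ge q-1$ is necessary.

Both theorems come from a criterion that applies to any convex body. Instead of measuring the body by volume, we place a probability density on it and ask how far the density can be moved. For a function $\rho$ and a set $L$, define the \emph{erosion}
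\[(\rho\ominus L)(x)=\inf_{y\in L}\rho(x+y).\]
Similarly, for a set $U$, let $U\ominus L=\{x:\ x+L\subset U\}$. For a probability density $\rho$, let
\[\tau_\rho(L)=\int_0^\infty\!\!\int(\rho\ominus tL)(x)\,dx\,dt.\]
This number does not change when $L$ is translated.

\begin{theorem}\label{Main}
Let $\Lambda$ be a lattice, let $K$ be a convex body in $\lin\Lambda$, and let $\rho$ be a continuous probability density on $\lin\Lambda$ that vanishes outside $K$. Suppose that, for every $m\ge1$ and every lattice projection $P$ of rank $m$, there is a compact convex set $L\subset\lin\Lambda$ with $\vol(PL)>0$ and
\[\big(m!\vol(PL)\big)^{1/m}\,\tau_\rho(L)>1.\]
Then every translate of $K$ in $\lin\Lambda$ has a point of $\Lambda$ in its relative interior.
\end{theorem}

What matters is that $L$ may depend on $P$. If $L$ is $m$-dimensional, then only $m$ directions of $\rho$ are being tested, and the dimension of $K$ drops out.

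To prove Theorem \ref{Main}, we construct a nonzero Laurent series whose exponents lie in the given translate of $K$. The outline is taken from OpenAI's proof of Fujita's freeness conjecture \cite{OAI}. From there we borrow the idea of balancing a log discrepancy against an exponential sum of vanishing orders, the variation along the center of a minimizer, and the Brunn--Minkowski count of initial exponents. We prove all that we use of these. The new step is to attach weights to the monomials and to optimize the weights as well. The optimal weights are not explicit, but the following lemma says that they withstand erosion at least as well as the density that we started with.

Call a real function $\kappa$ on the finite subsets of $\Z^r$ a \emph{rank function} if it is nondecreasing and translation invariant, $\kappa(\emptyset)=0$, $\kappa(\{0\})=1$, and
\[\kappa(U\cup V)+\kappa(U\cap V)\le\kappa(U)+\kappa(V).\]
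For a finitely supported $g:\Z^r\to\R_{\ge0}$, let
\[\hat\kappa(g)=\int_0^\infty\kappa(\{g>t\})\,dt\qquad\text{and}\qquad\|g\|=\sum_ag(a).\]

\begin{lemma}\label{Compare}
Let $\kappa$ be a rank function, and let $p$ be a probability distribution on $\Z^r$ with finite support $\Omega$. Suppose that $g$ minimizes
\[\hat\kappa(g)-\sum_{a\in\Omega}p(a)\log g(a)\]
among the functions that are positive on $\Omega$ and zero elsewhere. Then, for every finite nonempty $L\subset\Z^r$,
\[\hat\kappa(g\ominus L)\ge\|p\ominus L\|.\]
\end{lemma}

Section 2 contains examples, including a dimension-free form of Kronecker's theorem and an answer to a question about difference bodies. We prove Lemma \ref{Compare} in Section 3. In Section 4 we set up the minimization and show that its solution is concentrated at a point, and in Section 5 we deduce Theorem \ref{Main}. In Section 6 we apply it to cubes and obtain Theorems \ref{Cube} and \ref{Additive}. Our proofs show that the lattice points exist; they do not give an efficient way to find them.

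\section{Examples}

We begin with two applications of Theorem \ref{Cube}.

\begin{example}
Corollary \ref{Semigroup}, with $d=1$. If $a_1,\ldots,a_n$ are relatively prime positive integers with Frobenius number $F$, then
\[F+\sum_ia_i<e\pi\,\eta(\Lambda)\sum_ia_i.\]
\end{example}
To see this, take all of the $x_i$ equal. The left side is the largest exponent $A\cdot\max(s)$, by a theorem of Scarf and D.~Shallcross \cite{SS}. For $n=2$ it equals $a_1a_2$, and $\eta(\Lambda)=(a_1^2+a_2^2)^{1/2}$, so the two sides have the same order when $a_1$ and $a_2$ do.

\begin{example}\label{Kron}
Theorem \ref{Cube}, as a transference theorem. If $\Lambda\subset\R^n$ has rank $n$, and every nonzero vector of the dual lattice $\Lambda^*$ has $\ell_\infty$ norm at least $1$, then every point of $\R^n$ is at $\ell_\infty$ distance less than $e\pi$ from $\Lambda$.
\end{example}
Indeed, the dual of $\Lambda_P$ is $\Lambda^*\cap W$, where $W=\lin\Lambda_P$. The section $W\cap(-1,1)^n$ has volume at least $2^m$, by Vaaler's theorem \cite{V}, and it contains no nonzero point of $\Lambda^*$. Minkowski's theorem gives $\det(\Lambda^*\cap W)\ge1$, so $\eta(\Lambda)\le1$.

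Here is a specific case. Let $\omega\in\R^n$, $Q>0$, and $0<\delta\le1$. Suppose that $\dist(\langle k,\omega\rangle,\Z)\ge\delta$ for all nonzero $k\in\Z^n$ with $\|k\|_\infty<Q$. The lattice $\{(\delta t,Q(t\omega-k)):\ t\in\Z,\ k\in\Z^n\}$ then satisfies the hypothesis of Example \ref{Kron}. So, for every $x\in\R^n$, there is an integer $t$ with
\[|t|<e\pi/\delta\qquad\text{and}\qquad\dist(t\omega_i-x_i,\Z)<e\pi/Q\quad\text{for all }i.\]
This is Kronecker's approximation theorem without the logarithm of the dimension that appears in the Fourier-analytic versions (see \cite{GM}).

Next we look at the limits of criteria such as Theorem \ref{Main}.

\begin{example}
The constant $1$ in Theorem \ref{Main} cannot be lowered. Let $\Lambda=\Z^r$ and $K=\conv\{0,r\e_1,\ldots,r\e_r\}$, which has no interior lattice point.
\end{example}
Every lattice projection has $m!\vol(PK)\ge r^m$. Since $K\ominus tK=(1-t)K$ for $0\le t\le1$, continuous approximations $\rho$ of the uniform density have $\tau_\rho(K)$ close to $1/(r+1)$. So the theorem would be false with any constant less than $r/(r+1)$ in place of $1$.

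For the last example, let $\mu(K)$ be the least $\mu$ with $\mu K+\Z^n=\R^n$. Volumes of projections hardly distinguish $K$ from $K-K$. Whether $\mu(K)/\mu(K-K)$ is bounded was considered by D.~Dadush and is listed as open in \cite{RR}. It is not bounded, even for simplices.

\begin{example}
For $n=2^k-1$, there is a simplex $K\subset\R^n$ with
\[\mu(K)\ge2\sqrt k\,\mu(K-K).\]
\end{example}
Index the coordinates by the internal nodes of a complete binary tree of depth $k$. For a leaf $l$, let $f_l(x)=\sum\pm x_v$, summed over the nodes $v$ above $l$, where the sign records whether the path to $l$ turns left or right at $v$. The map $x\mapsto f=(f_l(x))_l$ is an isomorphism onto the vectors of mean zero, so $K=\{x:\ \text{all }f_l(x)\ge-1\}$ is a simplex. If $x\in(\frac12+\Z)^n$, then by always taking the negative turn we reach a leaf with $f_l(x)\le-k/2$. Hence $\mu(K)\ge k/2$. On the other hand, if $\|x\|_\infty\le\frac12$, then $f_l(x)^2$ has mean at most $k/4$. The positive and negative parts $f^\pm$ therefore have a common mean $c\le\sqrt k/4$, and $f=(f^+-c)-(f^--c)$ shows that $x\in c(K-K)$. Hence $\mu(K-K)\le\sqrt k/4$.

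\section{Proof of Lemma \ref{Compare}}

Let $\kappa$, $p$, and $g$ be as in the lemma, and write $V_t=\{g>t\}$ and $p(U)=\sum_{a\in U}p(a)$. The function $\hat\kappa$ is the Lov\'asz extension of a submodular function, so it is convex and positively homogeneous, hence subadditive \cite{Lo}. We first show that it never pays to enlarge a level set of $g$.

\begin{lemma}\label{Level}
For every $t>0$ and every finite $U\subset\Z^r$,
\[t\big(\kappa(U\cup V_t)-\kappa(V_t)\big)\ge p(U\setminus V_t).\]
\end{lemma}

\begin{proof}
Since $\kappa$ is nondecreasing, we may assume that $U\subset\Omega\setminus V_t$. For small $\epsilon>0$, the definition of $\hat\kappa$ gives $\hat\kappa(g-\epsilon1_{V_t})=\hat\kappa(g)-\epsilon\kappa(V_t)$. Now $g+\epsilon1_U=(g-\epsilon1_{V_t})+\epsilon1_{U\cup V_t}$, so
\[\hat\kappa(g+\epsilon1_U)\le\hat\kappa(g)+\epsilon\big(\kappa(U\cup V_t)-\kappa(V_t)\big).\]
Since $g$ is a minimizer, letting $\epsilon\to0$ gives $\kappa(U\cup V_t)-\kappa(V_t)\ge\sum_{a\in U}p(a)/g(a)$. Finally, $g\le t$ on $U$.
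\end{proof}

The rest is an uncrossing argument of the kind used in parametric submodular minimization \cite{T}.

\begin{proofof}{Lemma \ref{Compare}}
Let $p'=p\ominus L$. For $t\ge0$, define
\[F(t)=\max_U\big(p'(U)-t\kappa(U)\big),\]
where $U$ runs over the subsets of the support of $p'$. This function is convex and piecewise linear, $F(0)=\|p'\|$, and $F(t)=0$ for large $t$.

Fix $t>0$, and let $U$ be a maximizer with as few elements as possible. Given $b\in L$, let $U'=U\cap(V_t-b)$. By translation invariance, submodularity, and Lemma \ref{Level},
\begin{align*}
t\big(\kappa(U)-\kappa(U')\big)&=t\big(\kappa(U+b)-\kappa((U+b)\cap V_t)\big)\\
&\ge t\big(\kappa((U+b)\cup V_t)-\kappa(V_t)\big)\\
&\ge p\big((U+b)\setminus V_t\big)\ \ge\ p'(U\setminus U').
\end{align*}
So $U'$ is also a maximizer, and therefore $U'=U$. This holds for all $b\in L$, so $U\subset V_t\ominus L=\{g\ominus L>t\}$. Wherever $F$ is differentiable, then,
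\[-F'(t)=\kappa(U)\le\kappa(\{g\ominus L>t\}).\]
Integrating over $t>0$ finishes the proof.
\end{proofof}

\section{Orders of Vanishing}

In this section and the next, we assume the hypothesis of Theorem \ref{Main}. After a linear change of coordinates, $\Lambda=\Z^r$ and $K\subset\R^r$. We start by putting the hypothesis in a discrete form. For $L\subset\Z^r$, write $L^+=L+\{0,1\}^r$.

\begin{lemma}\label{Discrete}
There are a positive integer $N$ and a probability distribution $p$ on $\Z^r$, whose support $\Omega$ lies in the interior of $NK$, with the following property. For every lattice projection $P$, of rank $m$, there are $\ell>0$, $h_0\ge1$, and finite sets $L_h\subset\Z^r$, indexed by the integers $h\ge h_0$, such that
\[m!\,|PL_h|\ge(\ell h)^m\qquad\text{and}\qquad\ell\sum_{h\ge h_0}\|p\ominus L_h^+\|>N+\tfrac12.\]
\end{lemma}

\begin{proof}
For large $N$, let $p(a)$ be proportional to $\rho(a/N)$. Since $\rho$ vanishes on the boundary of $K$, the support is as required. Fix a convex body $L$ and an $h_0$, and let $L_h=hL\cap\Z^r$. Uniform continuity of $\rho$ and Fatou's lemma, applied to the Riemann sums, give
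\[\liminf_{N\to\infty}\frac1N\sum_{h\ge h_0}\|p\ominus L_h^+\|\ge\tau_\rho(L).\]
So it is enough to find \emph{finitely many} triples $(L,\ell,h_0)$, each with $\ell\tau_\rho(L)>1$, such that every $P$ satisfies $m!|PL_h|\ge(\ell h)^m$, for all $h\ge h_0$, for one of them.

Choose a positive integer $D$ with $D^{1/r}\tau_\rho([0,1]^r)>1$. Suppose that some $m$ columns of $P$ have determinant at least $D$ in absolute value. The quotient of $\Z^m$ by these columns is a finite group of order at least $D$, generated by the other columns. The sums of at most $D-1$ of the other columns, with repetitions, therefore reach at least $D$ cosets. Hence $|P\{0,\ldots,h\}^r|\ge Dh^m$ for $h\ge D$, and the triple $([0,1]^r,D^{1/r},D)$ serves for all such $P$.

The remaining $P$ have bounded Pl\"ucker coordinates, so there are finitely many of them up to $GL_m(\Z)$. For each, take the set $L$ given by the hypothesis. By monotone convergence, we may thicken $L$ slightly and keep the strict inequality, and then we may assume that $0$ is in its interior. Every point of a fiber $P^{-1}(y)$, $y\in\Z^m$, is within a fixed distance of an integer point of that fiber. So $PL_h\supset\Z^m\cap(h-c)PL$ for some constant $c$ and all large $h$, and $|PL_h|\ge(1-o(1))h^m\vol(PL)$. Now choose $\ell$ strictly between $1/\tau_\rho(L)$ and $(m!\vol(PL))^{1/m}$, and take $h_0$ large.
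\end{proof}

Fix $N$, $p$, and $\Omega$ from now on, and let $M=|\Omega|$. Let $T=(\C^*)^r$, let $\mathcal R$ be the ring of Laurent polynomials in $\z=(z_1,\ldots,z_r)$, and let $\omega=\bigwedge_idz_i/z_i$. For $U\subset\Z^r$, let $\mathcal R_U$ be the span of the $\z^a$ with $a\in U$.

A \emph{weighted chart} consists of a birational morphism $Y\to T$ from a smooth variety, a point of $Y$, regular parameters $x_1,\ldots,x_r$ at that point, and weights $\alpha\in\R^r_{\ge0}$. For a function $f$ regular at the point, let $v(f)$ be the least value of $\langle\alpha,\beta\rangle$ over the monomials $x^\beta$ in its Taylor series. This defines a valuation on $\C(T)$, which is nonnegative on $\mathcal R$ and zero on each $\z^a$. We use the letter $v$ for the chart as well. Writing $\omega=J\,dx_1\wedge\cdots\wedge dx_r$, the \emph{log discrepancy} of the chart is
\[\ld(v)=\sum_i\alpha_i+v(J).\]

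Given nonzero $s_1,\ldots,s_M\in\mathcal R$, Hironaka's theorem \cite{H} provides a \emph{resolution}. This is a proper birational morphism $\sigma:X\to T$, with $X$ smooth, together with finitely many smooth divisors $E_i$ having simple normal crossings, such that the divisors of $s_j\circ\sigma$ and of $\sigma^*\omega$ are
\[\sum_io_{ij}E_i\qquad\text{and}\qquad\sum_i(k_i-1)E_i,\]
with integers $o_{ij}\ge0$ and $k_i\ge1$. (We allow $E_i$ to be disconnected.) Call a vector $u=(u_i)\ge0$ \emph{admissible} if the $E_i$ with $u_i>0$ have a common point, and write
\[v_j(u)=\sum_io_{ij}u_i,\qquad k(u)=\sum_ik_iu_i.\]
The next lemma collects three standard facts (compare \cite{JM} and \cite{OAI}).

\begin{lemma}\label{Res}
\begin{enumerate}
\item For each admissible $u$ there is a weighted chart with $v(s_j)=v_j(u)$ for all $j$, and $\ld(v)=k(u)$.
\item For each weighted chart there is an admissible $u$ with $v(s_j)=v_j(u)$ for all $j$, and $\ld(v)\ge k(u)$.
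\item As $s_1,\ldots,s_M$ range over $\mathcal R_\Omega\setminus\{0\}$, the resolutions can be chosen so that there are only finitely many possibilities for the numbers $o_{ij}$, $k_i$ and the set of admissible vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, take a common point of the $E_i$ with $u_i>0$. Choose parameters there that include an equation of every $E_i$ through the point. Give that equation the weight $u_i$, and give the other parameters weight zero.

For the second part, since $\sigma$ is proper, $v$ is nonnegative on the local ring of some closed point of $X$. Choose parameters $y_1,\ldots,y_r$ there that include equations of the $E_i$ through the point. Let $u_i=v(y_i)$ for these divisors, and $u_i=0$ for the rest. Units have value zero, so $v(s_j)=v_j(u)$. Setting $k_i=1$ for the parameters that do not define an $E_i$, we have
\[J\prod_lx_l=(\text{unit})\cdot\prod_iy_i^{k_i}\cdot\det\Big(\frac{x_l}{y_i}\frac{\partial y_i}{\partial x_l}\Big).\]
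The operator $x_l\,\partial/\partial x_l$ creates no new monomials in a Taylor series. So $v(x_lf^{-1}\partial f/\partial x_l)\ge0$ for nonzero regular $f$, and hence for quotients of such functions. The determinant therefore has nonnegative value, and $\ld(v)\ge k(u)$.

For the third part, let $B$ be a smooth irreducible locally closed set of $M$-tuples. Resolve the hypersurface $\prod_js_j=0$ in $T\times B$ by a morphism that is an isomorphism away from it. By generic smoothness, after we replace $B$ by a dense open subset, the total space and all nonempty intersections of the divisors are smooth and surjective over $B$. The fibers are then resolutions, all with the same numerical data. Noetherian induction completes the proof.
\end{proof}

A \emph{configuration} consists of an ordering $a^1,\ldots,a^M$ of $\Omega$, numbers $g_1\ge\cdots\ge g_M>0$, Laurent polynomials
\[s_j\in\z^{a^j}+\lin\{\z^{a^i}:\ i<j\},\]
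and a weighted chart $v$. Its \emph{cost} is
\[\Phi=N\ld(v)+\sum_jg_je^{-v(s_j)}-\sum_jp(a^j)\log g_j.\]

\begin{lemma}\label{Min}
The cost has a minimum. It is attained by a chart that comes from an admissible vector $u^*$ on a resolution of $s_1,\ldots,s_M$. At any minimum, $\sum_jg_je^{-v(s_j)}=1$.
\end{lemma}

\begin{proof}
By Lemma \ref{Res}, the infimum of $\Phi$ is the least of the infima of finitely many continuous functions of $(g,u)$, where $u$ ranges over a finite union of closed cones. Since $s_1$ is a monomial, $v_1(u)=0$. Since also $g_1\ge\sum_jp(a^j)g_j$, each of these functions is at least
\[Nk(u)+\sum_jp(a^j)(g_j-\log g_j).\]
Its sublevel sets are therefore compact. For the last statement, multiply all of the $g_j$ by a common factor and differentiate.
\end{proof}

Fix such a minimum, with its resolution $\sigma:X\to T$. Number the divisors so that $u_i^*>0$ exactly for $i\le c$, and let $F$ be an irreducible component of $E_1\cap\cdots\cap E_c$. (If $c=0$, let $F=X$.) Our goal in the rest of this section is the following.

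\begin{lemma}\label{Point}
The variety $Z=\sigma(F)$ is a single point.
\end{lemma}

Our hypothesis concerns only lattice projections, while $Z$ could be any subvariety of $T$. The next lemma connects the two.

\begin{lemma}\label{Proj}
If $Z\subset T$ is irreducible of dimension $m\ge1$, then there is a lattice projection $P$ of rank $m$ such that, for every finite $L\subset\Z^r$, the restriction of $\mathcal R_L$ to $Z$ has dimension at least $|PL|$.
\end{lemma}

\begin{proof}
Some $m$ of the coordinates are algebraically independent on $Z$. On the field that they generate, take the valuation with values in $\Z^m$ that sends a polynomial to its lexicographically least exponent. Extend it to a valuation $\nu$ of the finite extension $\C(Z)$. The new value group is torsion-free and contains $\Z^m$ with finite index. So the homomorphism $a\mapsto\nu(\z^a)$ has image isomorphic to $\Z^m$, and we take it as $P$. Functions with distinct values of $\nu$ are linearly independent.
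\end{proof}

\begin{proofof}{Lemma \ref{Point}}
Suppose that $m=\dim Z\ge1$. Take a general point of $F$. It lies on no $E_i$ with $i>c$, its image $\zeta$ is a smooth point of $Z$, and $F\to Z$ is a submersion there. After renumbering, the functions $y_i=z_i-\zeta_i$, $i\le m$, are regular parameters of $Z$ at $\zeta$. We may then choose regular parameters $x_1,\ldots,x_{r-m},y_1,\ldots,y_m$ on $X$ such that $x_i$ defines $E_i$ for $i\le c$. Give the $x_i$ the weights $\alpha=(u_1^*,\ldots,u_c^*,0,\ldots,0)$, and give the $y_i$ weight zero. This chart $v$ attains the minimum cost.

\emph{Initial exponents.} Order the monomials $x^\beta y^\gamma$ first by $\langle\alpha,\beta\rangle$, then by $|\gamma|=\sum_i\gamma_i$, and then lexicographically. This is a well-ordering that respects multiplication. Let $\ini(s)$ be the exponent $(\beta,\gamma)$ of the least monomial in the Taylor series of $s$. For finite $U\subset\Z^r$, define
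\[\Gamma(U)=\{\ini(s):\ 0\ne s\in\mathcal R_U\},\qquad\Gamma_\beta(U)=\{\gamma:\ (\beta,\gamma)\in\Gamma(U)\}.\]
By Gaussian elimination, $\mathcal R_U$ has a basis with distinct initial exponents, and $|\Gamma(U)|=|U|$. Let $I_t$ be the ideal of all $s\in\mathcal R$ with $v(s)>t$. Using such a basis, we see that
\[\kappa(U):=\sum_{(\beta,\gamma)\in\Gamma(U)}e^{-\langle\alpha,\beta\rangle}=\int_0^\infty e^{-t}\dim\big(\text{image of $\mathcal R_U$ in $\mathcal R/I_t$}\big)\,dt.\]
The dimension of the span of a set of vectors is nondecreasing and submodular. Here it is also translation invariant, because monomials are units. So $\kappa$ is a rank function.

Regard $g$ as a function on $\Omega$, and let $U_j=\{a^1,\ldots,a^j\}$ and $g_{M+1}=0$. The image of $\mathcal R_{U_j}$ in $\mathcal R/I_t$ is spanned by those $s_i$, $i\le j$, that have $v(s_i)\le t$. Therefore
\[\hat\kappa(g)=\sum_j(g_j-g_{j+1})\kappa(U_j)\le\sum_jg_je^{-v(s_j)}.\]
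Equality holds if we replace each $s_j$ by an $s_j'$ whose initial exponent $(\beta^j,\gamma^j)$ is the one element of $\Gamma(U_j)\setminus\Gamma(U_{j-1})$. So the $s_j'$ also give a configuration of minimum cost. The same construction applies to any positive function on $\Omega$, after reordering $\Omega$. It follows that $g$ satisfies the hypothesis of Lemma \ref{Compare}.

\emph{An upper bound.} Give each $y_i$ a small weight $\epsilon>0$. The Jacobian $J$ is a unit times a monomial in $x_1,\ldots,x_c$, so $\ld(v)$ increases by exactly $m\epsilon$. By our choice of ordering, $v(s_j')$ increases by $\epsilon|\gamma^j|$. The cost cannot decrease, so $\sum_jg_je^{-\langle\alpha,\beta^j\rangle}|\gamma^j|\le mN$. With the last statement of Lemma \ref{Min}, this gives
\begin{equation}\label{Upper}
\int_0^\infty\sum_{(\beta,\gamma)\in\Gamma(\{g>t\})}e^{-\langle\alpha,\beta\rangle}\Big(|\gamma|+\frac m2\Big)\,dt\le m\Big(N+\frac12\Big).
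\end{equation}

\emph{A lower bound.} Take $P$ from Lemma \ref{Proj}, and take $\ell$ and the sets $L_h$ from Lemma \ref{Discrete}. If $s\in\mathcal R$ does not vanish on $Z$, then the terms of weight zero in its Taylor series give its restriction to $F$. This restriction is pulled back from $Z$, so it involves only the $y_i$. Therefore $|\Gamma_0(L_h)|\ge|PL_h|$. Products of distinct $y_i$ show that $\Gamma_0(\{0,1\}^r)\supset\{0,1\}^m$. Since initial exponents add under multiplication,
\[\Gamma_\beta(U\ominus L_h^+)+\Gamma_0(L_h)+\{0,1\}^m\subset\Gamma_\beta(U)\]
for every finite $U$ and every $\beta$.

For finite nonempty $C,D\subset\Z^m$, the Brunn--Minkowski inequality applied to $C+[0,1]^m$ and $D+[0,1]^m$ says that
\[|C+D+\{0,1\}^m|^{1/m}\ge|C|^{1/m}+|D|^{1/m}.\]
So, if we define $b\ge0$ by $|\Gamma_\beta(U)|=b^m/m!$, then
\[\ell\sum_{h\ge h_0}|\Gamma_\beta(U\ominus L_h^+)|\le\frac{\ell}{m!}\sum_{h\ge1}\max(b-\ell h,0)^m\le\frac{b^{m+1}}{(m+1)!}.\]
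Among the subsets of $\R^m_{\ge0}$ of volume $b^m/m!$, the integral of the coordinate sum is least on the simplex where that sum is at most $b$. Applying this to $\Gamma_\beta(U)+[0,1]^m$,
\[\sum_{\gamma\in\Gamma_\beta(U)}\Big(|\gamma|+\frac m2\Big)\ge\frac{m\,b^{m+1}}{(m+1)!}\ge m\ell\sum_{h\ge h_0}|\Gamma_\beta(U\ominus L_h^+)|.\]
Now multiply by $e^{-\langle\alpha,\beta\rangle}$, sum over $\beta$, set $U=\{g>t\}$, and integrate over $t$. We find that the left side of \eqref{Upper} is at least
\begin{align*}
m\ell\sum_{h\ge h_0}\hat\kappa(g\ominus L_h^+)&\ge m\ell\sum_{h\ge h_0}\|p\ominus L_h^+\|&&\text{(by Lemma \ref{Compare})}\\
&>m\big(N+\tfrac12\big)&&\text{(by Lemma \ref{Discrete})}.
\end{align*}
This contradicts \eqref{Upper}.
\end{proofof}

\section{Finding the Lattice Point}

We keep the minimum fixed after Lemma \ref{Min}, with its original polynomials $s_j$. We now know that $\sigma(F)$ is a point $\zeta$, and in particular that $c\ge1$. We will combine the $s_j$ into a plurisubharmonic weight that fails to be integrable only at $\zeta$. The following lemma tells us which combinations to use.

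\begin{lemma}\label{Weights}
There is a nonempty compact set $W$ of probability vectors in $\R^M$ such that the function $\bar v(u)=\frac1N\min_{w\in W}\sum_jw_jv_j(u)$ satisfies $\bar v(u)\le k(u)$ for all admissible $u$, with equality at $u^*$.
\end{lemma}

\begin{proof}
For a probability vector $w$, let $\mathcal H(w)=\sum_jw_j\log(g_j/w_j)$. This function is continuous and concave, and Jensen's inequality gives
\begin{equation}\label{Gibbs}
\log\sum_jg_je^{-v_j(u)}=\max_w\Big(\mathcal H(w)-\sum_jw_jv_j(u)\Big).
\end{equation}
Let $W=\{w:\ \mathcal H(w)\ge Nk(u^*)\}$. At $u^*$ the left side of \eqref{Gibbs} is zero, so $\sum_jw_jv_j(u^*)\ge Nk(u^*)$ for all $w\in W$.

Let $u$ be admissible and $t\ge0$. Compare our minimum with the configuration in which $u^*$ is replaced by $tu$ and $g$ is divided by $\sum_jg_je^{-tv_j(u)}$. We get
\[tNk(u)+\log\sum_jg_je^{-tv_j(u)}\ge Nk(u^*).\]
Set $f_0(w)=\mathcal H(w)-Nk(u^*)$ and $f_1(w)=Nk(u)-\sum_jw_jv_j(u)$. By \eqref{Gibbs}, we have shown that $\max_w(f_0+tf_1)\ge0$ for all $t\ge0$.

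It remains to find a $w$ with $f_0(w)\ge0$ and $f_1(w)\ge0$. If there were none, we could strictly separate the origin from the closed convex set $\bigcup_w\big((f_0(w),f_1(w))-\R^2_{\ge0}\big)$. This would give $t_0,t_1\ge0$ with $\max_w(t_0f_0+t_1f_1)<0$. Increasing $t_0$ slightly and dividing by it, we would have a contradiction.
\end{proof}

Write $\Log\z=(\log|z_1|,\ldots,\log|z_r|)$, and let $h_C(\xi)=\max_{x\in C}\langle x,\xi\rangle$ be the support function of a compact convex set $C$.

\begin{lemma}\label{Psh}
There are a plurisubharmonic function $\psi$ on $T$, a number $\delta>0$, and a compact convex set $C$ in the interior of $K$ such that
\begin{enumerate}
\item $\psi-\delta\log(1+|\z|^2)$ is plurisubharmonic,
\item $\psi(\z)\le h_C(\Log\z)+O(1)$, and
\item $e^{-2\psi}$ is locally integrable on $T\setminus\{\zeta\}$, but is not integrable on any neighborhood of $\zeta$.
\end{enumerate}
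\end{lemma}

\begin{proof}
Define
\[\varphi(\z)=\frac1N\max_{w\in W}\sum_jw_j\log|s_j(\z)|,\]
with $0\log0=0$. The sum is upper semicontinuous in $(w,\z)$ and $W$ is compact, so $\varphi$ is plurisubharmonic. Also $\varphi\le h_{C_0}(\Log\z)+O(1)$, where $C_0=\frac1N\conv\Omega$ lies in the interior of $K$. Fix $B>k(u^*)/\min_{i\le c}u_i^*$, and let
\[\psi=(1-\delta)\varphi+B\delta\log|\z-\zeta|+\delta\log(1+|\z|^2).\]
For small $\delta$, the first two properties hold with $C=(1-\delta)C_0+(B+2)\delta[0,1]^r$.

For the third, we compute on $X$. Near any point of $X$, choose coordinates in which each $E_i$ through the point is $x_i=0$, and write $|x_i|=e^{-u_i}$. The vector $u$ is admissible, and
\[\varphi\circ\sigma=-\bar v(u)+O(1).\]
The pullback of the measure $|\omega|^2$ is comparable to $e^{-2k(u)}\,du$ times Lebesgue measure in the arguments of these $x_i$ and in the other coordinates. By Lemma \ref{Weights}, $(1-\delta)\bar v(u)-k(u)\le-\delta k(u)$. Since $\sigma$ is proper, it follows that $e^{-2(1-\delta)\varphi}$ is locally integrable on $T$. So $e^{-2\psi}$ is locally integrable away from $\zeta$.

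Near a general point of $F$, the functions $z_l-\zeta_l$ vanish where $x_1=\cdots=x_c=0$. So $\log|\z-\zeta|\le-\min_{i\le c}u_i+O(1)$. Up to a constant factor, the integrand in the variables $u_1,\ldots,u_c$ is therefore at least $e^{2f(u)}$, where
\[f(u)=(1-\delta)\bar v(u)+B\delta\min_{i\le c}u_i-k(u).\]
This function is continuous and positively homogeneous, and $f(u^*)>0$. It is thus positive on an open cone around $u^*$, and the integral diverges.
\end{proof}

We will use H\"ormander's theorem in the following form (see \cite[Section 4.4]{Ho} or \cite[Chapter 5]{De}). \emph{Let $\Ps i$ be a function on a pseudoconvex open subset of $\C^r$ such that $\Psi-\epsilon\log(1+|\z|^2)$ is plurisubharmonic for some $\epsilon>0$. If $\chi$ is smooth and compactly supported, and $\int|\bar\partial\chi|^2e^{-\Psi}<\infty$, then there is a smooth $\chi'$ with $\bar\partial\chi'=\bar\partial\chi$ and $\int|\chi'|^2e^{-\Psi}<\infty$.} Here the integrals are with respect to Lebesgue measure.

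\begin{proofof}{Theorem \ref{Main}}
Given $x\in\R^r$, we look for an integer point in $C+x$. The set $T\subset\C^r$ is pseudoconvex, and linear functions of $\Log\z$ are pluriharmonic on it. Apply H\"ormander's theorem with
\[\Psi=2\psi+2\langle x,\Log\z\rangle+2\log|z_1\cdots z_r|,\]
and with a $\chi$ that equals $1$ near $\zeta$. By Lemma \ref{Psh}, the hypothesis holds, and $\chi'(\zeta)=0$. So $\chi-\chi'$ is a nonzero holomorphic function on $T$. Let $\sum_ac_a\z^a$ be its Laurent series. By the growth bound in Lemma \ref{Psh},
\[\int_T|\chi-\chi'|^2e^{-2h_{C+x}(\Log\z)}\,|\omega|^2<\infty.\]
Integrating first over the tori $\Log\z=\xi$, we get
\[\sum_{a\in\Z^r}|c_a|^2\int_{\R^r}e^{2(\langle a,\xi\rangle-h_{C+x}(\xi))}\,d\xi<\infty.\]
If $a\notin C+x$, then the exponent is positive on an open cone, which forces $c_a=0$. Some $c_a$ is nonzero, and that $a$ lies in the interior of $K+x$.
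\end{proofof}

\section{The Cube}

To apply Theorem \ref{Main}, we take $L$ to be a parallelepiped. Its effect on a log-concave density is controlled by the total variation of the density in the directions of the edges. This is the quantity that is used in \cite{GFL} for the Koml\'os problem.

\begin{lemma}\label{TV}
Let $\rho$ be a compactly supported, continuously differentiable, log-concave probability density. If $L=\sum_{l=1}^m[0,\theta_l]$, then
\[\int\rho\ominus L\ge1-\frac12\sum_l\int|\partial_{\theta_l}\rho|.\]
\end{lemma}

\begin{proof}
For $t>0$, the set $K_t=\{\rho\ge t\}$ is convex, and $\{\rho\ominus L\ge t\}=K_t\ominus L$. Eroding a convex set by $[0,\theta]$ shortens each chord parallel to $\theta$ by at most $|\theta|$. We erode by one segment at a time, and the set only shrinks as we do so. Therefore
\[\vol(K_t\ominus L)\ge\vol(K_t)-\sum_l|\theta_l|\vol(K_t|\theta_l^\perp),\]
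where $K_t|\theta^\perp$ is the orthogonal projection. Integrate over $t$. The integral of $\vol(K_t|\theta^\perp)$ is the integral, over all lines parallel to $\theta$, of the maximum of $\rho$ on the line. That maximum is half of the variation of $\rho$ along the line.
\end{proof}

\begin{proofof}{Theorem \ref{Cube}}
Let $V=\lin\Lambda$, $\eta=\eta(\Lambda)$, $R=e\pi\eta$, and $K=V\cap[-R,R]^n$. Let $\phi(t)=\cos^2(\pi t/2R)$ for $|t|\le R$, and $\phi(t)=0$ otherwise. Let $\rho$ be the probability density on $V$ proportional to $\prod_i\phi(x_i)$. It is log-concave, and its gradient is Lipschitz. We claim that
\begin{equation}\label{Fisher}
\int_V|\partial_\theta\rho|\le\frac\pi R|\theta|=\frac{|\theta|}{e\eta}\qquad\text{for all }\theta\in V.
\end{equation}
Let $f=-(\log\phi)''=\pi^2/(2R^2\phi)$ on $(-R,R)$. By the Cauchy--Schwarz inequality and the identity $\int\partial_\theta^2\rho=0$,
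\[\Big(\int_K|\partial_\theta\rho|\Big)^2\le\int_K\frac{(\partial_\theta\rho)^2}{\rho}=\sum_i\theta_i^2\int_Kf(x_i)\rho(x)\,dx.\]
Suppose that $\theta_i\ne0$. Under $\rho$, the coordinate $x_i$ has a density of the form $\phi(t)b(t)$, where $b$ is even, and is log-concave by Pr\'ekopa's theorem on marginals. So $b$ is nonincreasing in $|t|$, while $f$ is nondecreasing in $|t|$. By Chebyshev's inequality for oppositely ordered functions,
\[\int_Kf(x_i)\rho(x)\,dx\le\frac{\int_{-R}^Rf\phi}{\int_{-R}^R\phi}=\frac{\pi^2}{R^2}.\]
This proves \eqref{Fisher}.

Given a lattice projection $P$ of rank $m$, let $L$ be a unit cube in $\lin\Lambda_P$. Then $\vol(PL)=1/\det\Lambda_P\ge\eta^{-m}$. By Lemma \ref{TV} and \eqref{Fisher},
\[\tau_\rho(L)\ge\int_0^{2e\eta/m}\Big(1-\frac{mt}{2e\eta}\Big)dt=\frac{e\eta}m.\]
Since $m!>(m/e)^m$, Theorem \ref{Main} applies, and the relative interior of $K+x$ meets $\Lambda$.
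\end{proofof}

For Theorem \ref{Additive} we have a cube of side $3$, and the proof works because $3>e$. We use a density that is nearly uniform, which is efficient in coordinate directions, but has smooth shoulders, which we need in the other directions.

\begin{proofof}{Theorem \ref{Additive}}
We may assume that $H\ne0$. List the elements of $B_1,\ldots,B_c$, with repetitions, as $b_1,\ldots,b_n$. Let $\Lambda$ be the kernel of the map $\Z^n\to H$ that sends $\e_i$ to $b_i$. It is enough to show that every translate of $(0,3)^n$ meets $\Lambda$. For then every coset of $\Lambda$ in $\Z^n$ meets $(-1,2)^n$, and so contains a $0$--$1$ vector.

\emph{The density.} For $0\le t\le2.8$, let $\phi_t$ be the function supported on $[0,3-t]$ that equals $\sin^2(5\pi x)$ on $[0,0.1]$, equals $1$ on $[0.1,2.9-t]$, and is symmetric about the midpoint. It is log-concave and continuously differentiable, and
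\[\phi_0\ominus[0,t]=\phi_t,\qquad\int\phi_t=2.9-t,\qquad\int\frac{(\phi_t')^2}{\phi_t}=10\pi^2.\]
Suppose that $\tilde\rho$ is a probability density proportional to $\prod_i\phi_{t_i}(x_i)$. Under $\tilde\rho$, the variables $\partial_i\log\tilde\rho$ are independent, with mean zero and variance $10\pi^2/(2.9-t_i)\le100\pi^2$. Therefore
\begin{equation}\label{Shoulder}
\int|\partial_\theta\tilde\rho|\le10\pi|\theta|\qquad\text{for all }\theta\in\R^n.
\end{equation}
We will apply Theorem \ref{Main} to $K=[0,3]^n$ and $\rho(x)=\prod_i(\phi_0(x_i)/2.9)$.

\emph{The parallelepiped.} Let $P$ be a lattice projection of $\Lambda$, of rank $m$. The group $H'=P\Z^n/\Z^m$ is a quotient of $H$. Let $j$ be its least number of generators. Then $j\le m$ and $|H'|\le q^j$. The lattice $P\Z^n$ has determinant $1/|H'|$, so every nonzero $m\times m$ minor of $P$ is at least $q^{-j}$ in absolute value.

The columns of $P$ belonging to any one of the $B_l$ generate a lattice that maps onto $H'$. Hence they have rank at least $j$. If $i<j$ independent columns have been chosen, then each $B_l$ offers at least $j-i$ columns outside their span. So there are at least $c^jj!$ ordered choices of $j$ independent columns, and at least $c^j$ unordered ones. Fix $m$ independent columns. Each independent set of $j$ columns can be completed to a basis by $m-j$ of these. There is therefore a set $I$ of $m-j$ column indices that can be completed to a basis in at least $c^j/\binom mj$ ways.

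If $j=0$, let $L=\sum_{i\in I}[0,\e_i]$, so that $\vol(PL)\ge1$. If $j\ge1$, choose a $j\times n$ matrix $P'$ such that
\[\det\big((P\e_i)_{i\in I},Px^1,\ldots,Px^j\big)=\det(P'x^1,\ldots,P'x^j)\]
for all $x^1,\ldots,x^j\in\R^n$. (This is $P$ followed by a suitably scaled quotient by the columns in $I$.) Let $\theta_1,\ldots,\theta_j$ be an orthonormal basis of the row space of $P'$, and let
\[L=\sum_{i\in I}[0,\e_i]+\frac{m}{250\pi j}\sum_{l=1}^j[0,\theta_l].\]
By the Cauchy--Binet formula, $\det(P'P'^{\mathsf T})\ge q^{-2j}c^j/\binom mj$. Since $\binom mj\le(em/j)^j$ and $250^2\pi^2e<2\cdot10^6$,
\[\vol(PL)^2=\Big(\frac m{250\pi j}\Big)^{2j}\det(P'P'^{\mathsf T})\ge\Big(\frac{c}{250^2\pi^2e\,q^2}\cdot\frac mj\Big)^j\ge1.\]

\emph{The erosion.} Let $0\le t\le2.8$. Eroding $\rho$ by $\sum_{i\in I}[0,t\e_i]$ leaves $(1-t/2.9)^{m-j}$ times a density $\tilde\rho$ as in \eqref{Shoulder}. By Lemma \ref{TV}, eroding by the other $j$ edges of $tL$ removes at most a fraction $mt/50$ of what is left. Therefore
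\begin{align*}
\tau_\rho(L)&\ge\int_0^{2.8}\Big(1-\frac t{2.9}\Big)^m\Big(1-\frac{mt}{50}\Big)dt\\
&\ge\frac{2.9}{m+1}\Big(1-\frac1{29^2}-\frac{2.9}{50}\Big)>\frac{e}{m+1}.
\end{align*}
Since $m!\ge((m+1)/e)^m$ and $\vol(PL)\ge1$, the hypothesis of Theorem \ref{Main} holds, and the theorem follows.
\end{proofof}

\end{document}
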